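# The algebraic K-theory of the chromatic spheres and descent from Lubin–Tate theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $n\ge1$, we identify the $T(n+1)$-local algebraic K-theory of the $T(n)$-local sphere. It is the Frobenius fixed points of the localized circle Tate construction of the $T(n+1)$-local sphere. This follows from a fibre sequence relating K-theory to cyclic homology, valid for all ring spectra. We then prove that $K(n+1)$-local K-theory satisfies hyperdescent for the full Morava stabilizer group acting on Lubin–Tate theory $E_n$, and that it satisfies $K(n)\oplus K(n+1)$-local purity. Finally, we show that the Morava module of the K-theory of $E_n$ is computed by a two-term complex attached to a Galois extension of a local field of characteristic $p$.

## 1. Introduction

Fix a prime $p$ and an integer $n\geq 1$, and put $q=p^{n+1}$. *Ring* means $\mathbb E_1$-ring and *commutative ring* means $\mathbb E_\infty$-ring. We write $\mathbf K$ for algebraic K-theory, $\mathbb T$ for the circle, and
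$$L=L_{T(n+1)},\qquad \hat L=L_{K(n+1)}.$$
For an endomorphism $\varphi$ of a spectrum $W$, we write $W^{\varphi=1}$ for the fibre of $\varphi-1$.

Waldhausen [Wa] proposed studying $\mathbf K(\mathbb S)$ through the K-theory of the chromatic localizations of $\mathbb S$. Ausoni and Rognes [AR1, AR2] proposed obtaining $\mathbf K(\mathbb S_{K(n)})$ from $\mathbf K(E_n)$ by descent for the extended Morava stabilizer group $\mathbb G_n$. Bayındır [Ba] studies a tame part of this extension at height one, and names $\mathbf K(E_n)$ as the next problem.

### Previous results

- **Purity and redshift.** By [LMMT, CMNN], the $T(m)$-localization of $\mathbf K(L_n^f\mathbb S)$ agrees with that of $\mathbf K(\mathbb S_{(p)})$ for $1\le m\le n$ and vanishes for $m\ge n+2$. The remaining localization is $L\mathbf K(\mathbb S_{T(n)})$, which is nonzero by [Yu, BSY]. Levy [Le] described it for $n=1$ in terms of TC. To my knowledge no explicit description was known for $n\geq2$.
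- **Computations.** There are computations at height one [AR1, Au, Ba], and results for $BP\langle n\rangle$ at all heights [HW, AK].
- **Cyclic homology.** For odd $p$ and connective rings, Devalapurkar and Raksit [DR] proved the analogue of Theorem A(1) below for $n=0$, following [AMMN].
- **Finite descent.** Galois descent for $L\mathbf K$ is known for finite and $\pi$-finite $p$-groups [CMNN, BMCSY]. Burklund and Clausen have announced it for all finite groups (see [Ji, Remark 3.30]).
- **Profinite descent.** Beyond étale extensions [CM], the known positive result is hyperdescent of $\hat L\mathbf K$ along the cyclotomic $\mathbb Z_p^\times$-tower [BMCSY]. That paper raises the question of hyperdescent for $\mathbb G_n$. For $L\mathbf K$, even cyclotomic hyperdescent fails [BHLS].

### New results

**Theorem A.**

1. *For every ring $R$ there is a natural fibre sequence*
$$L\,\Sigma\mathrm{THH}(R)_{h\mathbb T}\longrightarrow L\mathbf K(R)\longrightarrow L\mathbf K(L_{T(n)}R).$$
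2. *Let $Y$ be a $T(n+1)$-local commutative ring, let $y=\tau_{\ge0}Y$, and let $r$ be a connective ring. The cyclotomic Frobenius induces an endomorphism $\varphi$ of $L(y\otimes \mathrm{THH}(r))^{t\mathbb T}$. Naturally in $Y$ and $r$,*
$$L\big(Y\otimes \mathbf K(L_{T(n)}r)\big)\simeq\big(L(y\otimes\mathrm{THH}(r))^{t\mathbb T}\big)^{\varphi=1}.$$

Here and below, localization is applied after taking orbits, fixed points or Tate constructions.

Let $E=E_{n+1}$ be the Lubin–Tate theory of the Honda formal group over $\mathbb F_q$. Write $\mathfrak m$ for the maximal ideal of $\pi_0E$, and $E^\vee_*W=\pi_*\hat L(E\otimes W)$. Choose a coordinate $x\in E^0(\mathbb{CP}^\infty)$ with $[p](x)\equiv x^q \bmod \mathfrak m$, and put
$$\mathcal E=(\pi_0E)((x))^\wedge_{\mathfrak m},\qquad \varphi(f)(x)=f([p](x)).$$
The ring $\mathcal E$ is complete regular local, with residue field $\mathbb F_q((x))$.

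**Theorem B.**

1. *There are equivalences*
$$L\mathbf K(\mathbb S_{T(n)})\simeq\big(L\,\mathbb S_{T(n+1)}^{t\mathbb T}\big)^{\varphi=1},\qquad \hat L\mathbf K(\mathbb S_{K(n)})\simeq\big(\hat L\,\mathbb S_{K(n+1)}^{t\mathbb T}\big)^{\varphi=1}.$$
2. *The $T(n+1)$-local K-theory of the category of finite $p$-local spectra of type $\geq n+1$ is $L\Sigma\Sigma^\infty_+\mathbb{CP}^\infty$.*
3. *There is a $\mathbb G_{n+1}$-equivariant exact sequence*
$$0\to E_0^\vee \mathbf K(\mathbb S_{K(n)})\to\mathcal E\xrightarrow{\varphi-1}\mathcal E\to E^\vee_{-1}\mathbf K(\mathbb S_{K(n)})\to0.$$
*The kernel is $\pi_0E$. The cokernel is the completed free $\pi_0E$-module on $1$ and the $x^{-j}$ with $j>0$ and $q\nmid j$.*

**Theorem C.**

1. *Let $S$ be any nonzero $T(n)$-local commutative ring and $R$ any $T(n)$-local ring. Then*
$$\hat L\mathbf K(R)\simeq\mathrm{Tot}\ \hat L\mathbf K\big(L_{T(n)}(R\otimes S^{\otimes\bullet+1})\big).$$
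2. *For every $K(n)$-local ring $R$, the assignment $\mathbb G_n/U\mapsto \hat L\mathbf K(L_{K(n)}(R\otimes E_n^{hU}))$ is a hypercomplete sheaf on finite continuous $\mathbb G_n$-sets. Moreover, with continuous homotopy fixed points,*
$$\hat L\mathbf K(\mathbb S_{K(n)})\simeq\big(\hat L\mathbf K(E_n)\big)^{h\mathbb G_n}.$$
3. *A map of rings that is a $K(n)\oplus K(n+1)$-equivalence induces an equivalence on $\hat L\mathbf K$. In particular $\hat L\mathbf K(\mathbb S_{T(n)})\simeq\hat L\mathbf K(\mathbb S_{K(n)})$.*

In (1), $S$ need not be faithful over $\mathbb S_{T(n)}$. By [BHLS], one cannot replace $\hat L$ by $L$ in (2).

**Theorem D.** *For the open normal subgroups $U\subseteq\mathbb G_n$ there is a compatible system of finite étale $\mathbb G_n/U$-Galois $\mathcal E$-algebras $\mathcal E_U$, possibly disconnected. They carry commuting semilinear actions of $\varphi$ and $\mathbb G_{n+1}$, and there are $\mathbb G_n\times\mathbb G_{n+1}$-equivariant exact sequences*
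$$0\to E_0^\vee \mathbf K(E_n^{hU})\to\mathcal E_U\xrightarrow{\varphi-1}\mathcal E_U\to E^\vee_{-1}\mathbf K(E_n^{hU})\to0.$$
*The same holds for $\mathbf K(E_n)$, with $(\mathrm{colim}_U\,\mathcal E_U)^\wedge_{\mathfrak m}$ in place of $\mathcal E_U$.*

The system $(\mathcal E_U)$ is classified by a continuous homomorphism from the absolute Galois group of $\mathbb F_q((x))$ to $\mathbb G_n$. We do not identify this homomorphism explicitly.

### Method

The Frobenius of $y\otimes X$ factors through $y^{tC_p}\otimes X$. We show that, for suitable commutative rings $s$, the unit $y^{tC_p}\to y^{tC_p}\otimes\mathrm{THH}(s)$ has a $\mathbb T$-equivariant retraction. The retraction need not respect the Frobenius, but it still forces descent along $\mathbb S\to s$.

For Theorem A the retraction comes from the universal property of THH. For Theorem C we use Morava K-theory coefficients, and the retraction comes from a Hahn–Banach argument over $\mathbb F_q[[x]]$.

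The use of $y^{tC_p}$ as a ring of height $n$ is taken from Yuan [Yu]; see also [NS, AMMN, DR]. Theorem A(2) is modelled on the étale comparison theorem of Bhatt and Scholze [BS].

## 2. Results used

Call a spectrum *acyclic* if it is $T(n+1)$-acyclic. Bounded above spectra are $T(m)$-acyclic for all $m\ge1$, and $T(n)$-local spectra are acyclic. On $L_m$-local spectra, $L_{T(m)}$ and $L_{K(m)}$ agree. In particular $L_{T(m)}(\mathbb S_{K(m)}\otimes W)=L_{K(m)}W$.

We use the following theorems.

**(P) Purity** [LMMT, CMNN]. A map of rings that is a $T(n)\oplus T(n+1)$-equivalence induces an equivalence on $L\mathbf K$. For connective $r$, the trace $L\mathbf K(r)\to L\mathrm{TC}(r)$ is an equivalence.

**(R) Redshift** [Yu; BSY, Theorem 9.11]. If $s$ is commutative and $L_{T(n)}s\ne0$, then $\mathbf K(s)$ is not acyclic. Being a ring, it is then not $K(n+1)$-acyclic either.

**(B) Blueshift** [Ku]. If $Y$ is $T(n+1)$-local, then $Y^{tC_p}$ is acyclic.

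**(T) The formula for TC** [NS, Theorem II.4.10, Lemma II.4.2]. Let $Z$ be a bounded below cyclotomic spectrum. The map $Z^{t\mathbb T}\to(Z^{tC_p})^{h\mathbb T}$ is a $p$-completion, where we identify $\mathbb T/C_p$ with $\mathbb T$. After $p$-completion,
$$\mathrm{TC}(Z)=\mathrm{fib}\big(\varphi_Z^{h\mathbb T}-\mathrm{can}\colon Z^{h\mathbb T}\to Z^{t\mathbb T}\big).$$
The fibre of $\mathrm{can}$ is $\Sigma Z_{h\mathbb T}$. The two maps $\varphi_Z^{h\mathbb T}$ and $\mathrm{can}$ are lax symmetric monoidal.

**(C) Continuity** [CMM, Theorem 2.7]. The functor $\mathrm{TC}/p$ preserves colimits of connective cyclotomic spectra.

Give a connective spectrum $m$ the trivial cyclotomic structure. By (C), the map $m\otimes\mathrm{TC}(X)\to\mathrm{TC}(m\otimes X)$ is a $p$-adic equivalence for bounded below $X$. Indeed, mod $p$ both sides preserve colimits in $m$, and they agree for $m=\mathbb S$.

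## 3. Frobenius on the Tate construction

Let $Y$ be a $T(n+1)$-local commutative ring and $y=\tau_{\ge0}Y$.

**Lemma 3.1.** *For $H=C_p$ or $\mathbb T$, the map $Ly^{tH}\to LY^{tH}$ is an equivalence. In particular $y^{tC_p}$ is acyclic.*

*Proof.* The spectrum $W=\tau_{<0}Y$ is acyclic, so $W_{hH}$ is acyclic. The spectrum $W^{hH}$ is bounded above, so it is acyclic too. Hence $W^{tH}$ is acyclic. The last claim follows from (B). ∎

Let $m$ be a connective $y$-module and $X$ a bounded below cyclotomic spectrum. Give $m^{tC_p}$ its residual circle action, and define
$$P_m(X)=L(m\otimes X)^{t\mathbb T},\qquad D_m(X)=L(m^{tC_p}\otimes X)^{h\mathbb T}.$$
The Frobenius of $m\otimes X$ is the composite
$$m\otimes X\xrightarrow{\varphi_m\otimes1}m^{tC_p}\otimes X\xrightarrow{1\otimes\varphi_X}m^{tC_p}\otimes X^{tC_p}\to(m\otimes X)^{tC_p}.$$
By (T), the last two arrows induce a map $\beta\colon D_m(X)\to P_m(X)$.

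The spectrum $m^{tC_p}\otimes X$ is a $y^{tC_p}$-module, so it and its homotopy orbits are acyclic. Therefore $\mathrm{can}\colon D_m(X)\to L(m^{tC_p}\otimes X)^{t\mathbb T}$ is an equivalence. The first arrow thus induces a map $\alpha\colon P_m(X)\to D_m(X)$. By naturality of $\mathrm{can}$,
$$\beta\alpha\circ\mathrm{can}\simeq L\varphi_{m\otimes X}^{h\mathbb T}.\tag{3.1}$$

Write $\varphi$ both for $\beta\alpha$ on $P_m(X)$ and for $\alpha\beta$ on $D_m(X)$. The map $\alpha$ induces an equivalence of their fixed points, since both are the fibre of $\left(\begin{smallmatrix}-1&\beta\\ \alpha&-1\end{smallmatrix}\right)$ on $P_m(X)\oplus D_m(X)$. Put
$$\Phi_m(X)=P_m(X)^{\varphi=1}\simeq D_m(X)^{\varphi=1}.$$
These constructions are natural and exact in $m$ and $X$. For $m=y$, the functors and the transformations $\alpha,\beta$ are lax symmetric monoidal in $X$.

**Proposition 3.2.** *There is a natural fibre sequence*
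$$L(m\otimes\Sigma X_{h\mathbb T})\to L(m\otimes\mathrm{TC}(X))\to\Phi_m(X).$$
*If $r$ is an acyclic connective ring, then $\Phi_m(\mathrm{THH}(r))\simeq L(m\otimes\mathbf K(r))$ naturally in $r$.*

*Proof.* By (C), (T) and (3.1), the middle term is the fibre of the composite $(\varphi-1)\circ\mathrm{can}$. The outer terms are the fibres of its two factors. If $r$ is acyclic, then so is $\mathrm{THH}(r)$, and the second claim follows from (P). ∎

Let $s$ be a connective commutative ring. Put $\Theta=\mathrm{THH}(s)$ and $I=\mathrm{fib}(\mathbb S\to\Theta)$, formed in cyclotomic spectra. The fibre of $\mathbb S\to\mathrm{Tot}_j\,\Theta^{\otimes\bullet+1}$ is $I^{\otimes j+1}$, with transition maps induced by $I\to\mathbb S$ [MNN2, Proposition 2.14]. By exactness,
$$\mathrm{fib}\big(\Phi_m(X)\to\mathrm{Tot}_j\,\Phi_m(X\otimes\Theta^{\otimes\bullet+1})\big)\simeq\Phi_m(X\otimes I^{\otimes j+1}).\tag{3.2}$$

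**Proposition 3.3.** *Suppose that the unit $m^{tC_p}\to m^{tC_p}\otimes\Theta$ has a retraction as a map of spectra with $\mathbb T$-action. Then the composite of any two consecutive maps in the tower (3.2) is null. In particular*
$$\Phi_m(X)\simeq\mathrm{Tot}\,\Phi_m(X\otimes\Theta^{\otimes\bullet+1}).$$

*Proof.* The map $m^{tC_p}\otimes I\to m^{tC_p}$ is equivariantly null. Hence all transition maps in the tower $D_j=D_m(X\otimes I^{\otimes j})$ are null.

Put $\Phi_j=\Phi_m(X\otimes I^{\otimes j})$. There is a fibre sequence of towers $\Sigma^{-1}D_j\to\Phi_j\to D_j$. The map $\Phi_{j+2}\to\Phi_{j+1}$ becomes null in $D_{j+1}$, so it lifts to $\Sigma^{-1}D_{j+1}$. Its composite to $\Phi_j$ then factors through the null map $\Sigma^{-1}D_{j+1}\to\Sigma^{-1}D_j$. ∎

## 4. Proof of Theorem A

Define a connective commutative ring
$$s=\tau_{\geq0}\Big(y^{tC_p}\times_{L_{T(n)}(y^{tC_p})}\mathbb S_{T(n)}\Big).$$
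All three terms of the pullback are acyclic, by Lemma 3.1, so $s$ is acyclic. The projection $s\to\mathbb S_{T(n)}$ is a $T(n)$-equivalence, and hence so is the unit $\mathbb S\to s$.

The ring $\Theta=\mathrm{THH}(s)$ is the free commutative ring with $\mathbb T$-action on $s$ [NS, Proposition IV.2.2]. So the projection $s\to y^{tC_p}$ extends to an equivariant ring map $\Theta\to y^{tC_p}$. Multiplication then gives an equivariant retraction $y^{tC_p}\otimes\Theta\to y^{tC_p}$. For every connective ring $r$, Propositions 3.2 and 3.3 yield
$$\Phi_y(\mathrm{THH}(r))\simeq\mathrm{Tot}\ L\big(y\otimes\mathbf K(r\otimes s^{\otimes\bullet+1})\big).$$

All structure maps of $r\otimes s^{\otimes\bullet+1}$ are $T(n)$-equivalences between acyclic rings. By (P), the cosimplicial spectrum on the right is constant. Thus, naturally in $r$,
$$\Phi_y(\mathrm{THH}(r))\simeq L(y\otimes\mathbf K(r\otimes s)).$$
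Applying (P) again, we see that **$\Phi_y\circ\mathrm{THH}$ inverts all $T(n)$-equivalences of connective rings.**

Apply this to $r\to r'=\tau_{\ge0}L_{T(n)}r$. Since $r'$ is acyclic, we obtain
$$\Phi_y(\mathrm{THH}(r))\xrightarrow{\ \simeq\ }\Phi_y(\mathrm{THH}(r'))\simeq L(y\otimes\mathbf K(r'))\simeq L(Y\otimes\mathbf K(L_{T(n)}r)).$$
These maps do not involve $s$, and they are natural in $Y$ and $r$. This proves (2).

For (1), take $Y=\mathbb S_{T(n+1)}$ and $r=\tau_{\ge0}R$. The map $r\to R$ is a $T(n)\oplus T(n+1)$-equivalence, so we may replace $R$ by $r$ in all three terms. Now use Proposition 3.2 with $m=y$ and $X=\mathrm{THH}(r)$. By naturality along $r\to r'$, its second map is identified with $L\mathbf K(r)\to L\mathbf K(L_{T(n)}r)$. ∎

## 5. A retraction for every ring of height $n$

From now on take $Y=E$, and put $e=\tau_{\ge0}E$. Choose an $\mathbb E_1$-$E$-algebra structure on $E/\mathfrak m$ [An], and let $k=\tau_{\ge0}(E/\mathfrak m)$. Then $k$ is an $e$-algebra and a finite $e$-module, with $\pi_*k=\mathbb F_q[u]$ and $|u|=2$. For a $k$-module $W$ we have $LW=W[u^{-1}]$.

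Put
$$\kappa=k^{tC_p},\qquad \mathcal O=\kappa^{h\mathbb T}\simeq k^{t\mathbb T},\qquad O=\mathbb F_q[[x]].$$
Let $t$ be the complex orientation of degree $-2$ with $x=ut$. The standard computations of complex oriented Tate spectra give
$$\pi_*\mathcal O=O[t^{\pm1}],\qquad \pi_*\kappa=\pi_*\mathcal O/([p](t))=\pi_*\mathcal O/(x^{q-1}).\tag{5.1}$$
Every element of $\pi_*\mathcal O$ comes from the commutative ring $e^{t\mathbb T}$. These elements are therefore central in all the homotopy rings below.

**Lemma 5.1.** *For every left $\kappa$-module $N$ in spectra with $\mathbb T$-action, the equivariant map $\kappa\otimes_{\mathcal O}N^{h\mathbb T}\to N$ is an equivalence.*

*Proof.* For an equivariant right $\kappa$-module $Q$, consider the natural map
$$Q^{h\mathbb T}\otimes_{\mathcal O}N^{h\mathbb T}\to(Q\otimes_\kappa N)^{h\mathbb T}.$$
It is an equivalence for $Q=\kappa$. Let $\lambda$ be the standard character of $\mathbb T$. The complex orientation of $e$ gives an equivalence $S^{-\lambda}\otimes\kappa\simeq\Sigma^{-2}\kappa$ of equivariant modules, so the map is an equivalence for this module too.

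The cofibre of $S^{-\lambda}\to S^0$ is the dual of $\mathbb T_+$. Hence the map is an equivalence for the coinduced module $Q=\mathrm{Map}(\mathbb T_+,\kappa)$. In that case it is the underlying map of the one in the statement. ∎

**Proposition 5.2.** *Let $s$ be an acyclic connective commutative ring with $L_{T(n)}s\neq0$, and let $\Theta=\mathrm{THH}(s)$. Then $\kappa\to\kappa\otimes\Theta$ has a $\mathbb T$-equivariant left $\kappa$-linear retraction $\rho$.*

*Proof.* Let $\Delta=(\kappa\otimes\Theta)^{h\mathbb T}$, and consider the $O$-algebra $B=\pi_0\Delta$.

*The element $x$ is not nilpotent in $B$.* Otherwise $D_k(\Theta)=\Delta[u^{-1}]=\Delta[x^{-1}]$ would vanish, and so would $\Phi_k(\Theta)$. But $\Phi_k(\Theta)\simeq E/\mathfrak m\otimes\mathbf K(s)$ by Proposition 3.2, and this is nonzero by (R).

*The element $x$ lies in the Jacobson radical of $B$.* Let $b\in B$. By (5.1), $1-xb$ maps to a unit of $\pi_0(\kappa\otimes\Theta)$. Left and right multiplication by $1-xb$ are thus equivariant self-equivalences of $\kappa\otimes\Theta$. Taking fixed points shows that $1-xb$ is a unit.

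Let $\bar B$ be the quotient of $B$ by its $x$-power torsion. We claim that $1\notin x\bar B$. Otherwise some unit $1-xb$ would be torsion, making $x$ nilpotent. It follows that $O\to\bar B$ is injective with torsion-free cokernel $C$.

Let $J=O[x^{-1}]/O$. This is an injective $O$-module, and $\mathrm{End}_O(J)=O$ because $O$ is complete. Therefore
$$\mathrm{Ext}^1_O(C,O)=\mathrm{Hom}_O(\mathrm{Tor}_1^O(C,J),J)=0.$$
So there is an $O$-linear map $B\to O$ sending $1$ to $1$. Extend it to a map $\pi_*\Delta\to\pi_*\mathcal O$, by $t$-periodicity in even degrees and by zero in odd degrees.

The ring $\pi_*\mathcal O$ is a graded principal ideal domain. By the universal coefficient sequence, our map is realized by a map $\Delta\to\mathcal O$ of left $\mathcal O$-modules. This is a retraction of the unit. Now apply $\kappa\otimes_{\mathcal O}-$ and Lemma 5.1. ∎

## 6. Proofs of Theorems C and B

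**Proof of Theorem C(1).** Put $r=\tau_{\ge0}R$ and $s=\tau_{\ge0}S$. Both are acyclic. By (P), we must show that the tower
$$F_j=\mathrm{fib}\big(\hat L\mathbf K(r)\to\mathrm{Tot}_j\,\hat L\mathbf K(r\otimes s^{\otimes\bullet+1})\big)$$
has limit zero.

Call a tower *nilpotent* if, for some $N$, all its $N$-fold transition maps are null. By Proposition 3.2, $\{E/\mathfrak m\otimes F_j\}$ is the tower (3.2) for $m=k$ and $X=\mathrm{THH}(r)$. It is nilpotent by Propositions 3.3 and 5.2.

The spectra $W$ for which $\{W\otimes F_j\}$ is nilpotent form a thick tensor ideal. Let $W_0$ be a finite spectrum of type $n+1$. The module $E_*W_0$ has finite length, so $E\otimes W_0$ lies in the thick subcategory generated by $E/\mathfrak m$. By the Hopkins–Ravenel theorem [Ra, Chapter 8], $L_{n+1}\mathbb S$ lies in the thick tensor ideal generated by $E$. Hence $L_{n+1}W_0$ lies in our ideal.

Each $F_j$ is $L_{n+1}$-local, so $\{W_0\otimes F_j\}$ is nilpotent. Thus $W_0\otimes\lim F_j=0$. Since $\lim F_j$ is $K(n+1)$-local, it vanishes. ∎

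**Proof of Theorem C(3).** Take $S=\mathbb S_{K(n)}$ in (1). The cosimplicial ring is then constant, and for every ring $R$ we obtain
$$\hat L\mathbf K(L_{T(n)}R)\simeq\hat L\mathbf K(L_{K(n)}R).$$
Localizing Theorem A(1) therefore gives a natural fibre sequence
$$\hat L\,\Sigma\mathrm{THH}(R)_{h\mathbb T}\to\hat L\mathbf K(R)\to\hat L\mathbf K(L_{K(n)}R).$$
The first term inverts $K(n+1)$-equivalences, and the last inverts $K(n)$-equivalences. ∎

**Proof of Theorem C(2).** In this proof tensor products are $K(n)$-localized. For the rings that occur, this is the same as $T(n)$-localizing them.

Devinatz and Hopkins [DH] construct a presheaf $X\mapsto E_n(X)$ of commutative rings on finite continuous $\mathbb G_n$-sets, with $E_n(\mathbb G_n/U)=E_n^{hU}$; see also [Ro, §5.4]. It satisfies
$$L_{K(n)}\mathrm{colim}_U\,E_n^{hU}\simeq E_n,\qquad E_n(X)\otimes E_n\simeq\prod_XE_n,\tag{6.1}$$
where the second equivalence is natural in $X$.

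Apply (1) to the ring $R\otimes E_n(X)$, with $S=E_n$. It expresses $X\mapsto\hat L\mathbf K(R\otimes E_n(X))$ as the totalization of presheaves
$$X\mapsto\hat L\mathbf K(R\otimes E_n(X)\otimes E_n^{\otimes j+1})\simeq\prod_X\hat L\mathbf K(R\otimes E_n^{\otimes j+1}).$$
Each of these is the direct image of a spectrum along the canonical point of the topos, so it is a hypercomplete sheaf. Hypercomplete sheaves are closed under limits, which proves the first claim.

K-theory preserves finite products and filtered colimits. By (6.1) and (P), it follows that
$$\hat L\mathbf K(E_n^{\otimes j+1})\simeq\hat L\,\mathrm{colim}_U\prod_{(\mathbb G_n/U)^j}\mathbf K(E_n).$$
This is the $K(n+1)$-local spectrum of continuous $j$-cochains on $\mathbb G_n$ with values in $\hat L\mathbf K(E_n)$. For $R=\mathbb S_{K(n)}$, the totalization in (1) is therefore the continuous homotopy fixed point spectrum. ∎

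**Proof of Theorem B.** For (1), apply Theorem A(2) with $r=\mathbb S$ and with $Y=\mathbb S_{T(n+1)}$ or $Y=\mathbb S_{K(n+1)}$. Then use Lemma 3.1 and Theorem C(3).

For (2), the localization theorem identifies the spectrum in question with the fibre of $L\mathbf K(\mathbb S_{(p)})\to L\mathbf K(L_n^f\mathbb S)$. By (P) the target is $L\mathbf K(\mathbb S_{T(n)})$, so Theorem A(1) applies.

For (3), take $Y=E$ and $r=\mathbb S$. We have $\pi_*e^{t\mathbb T}=(\pi_0E)[[x]][t^{\pm1}]$. Applying $L$ inverts $u=xt^{-1}$ and completes at $\mathfrak m$, so $\pi_*P_e(\mathbb S)=\mathcal E[u^{\pm1}]$.

For a trivial cyclotomic spectrum, $\varphi^{h\mathbb T}$ is pullback along the $p$-th power map of $B\mathbb T$, followed by $\mathrm{can}$. By (3.1), the $E$-algebra endomorphism $\varphi$ is therefore $f(x)\mapsto f([p](x))$. Theorems A(2) and C(3) give the exact sequence, and naturality in $Y$ gives its equivariance.

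Let $C$ be the completed free module in the statement, and consider
$$(\varphi-1,\ \mathrm{incl})\colon\ (\mathcal E/\pi_0E)\oplus C\longrightarrow\mathcal E.$$
This is a map of complete flat $\pi_0E$-modules. Modulo $\mathfrak m$, the operator $\varphi-1$ is bijective on $x\mathbb F_q[[x]]$, kills constants, and sends $x^{-j}$ to $x^{-qj}-x^{-j}$. So the displayed map is an isomorphism modulo $\mathfrak m$, and hence an isomorphism. ∎

## 7. Proof of Theorem D

Take $s=\tau_{\ge0}E_n$ and $\Theta=\mathrm{THH}(s)$. The extension $E_n^{hU}$ splits over $E_n$. We will descend the resulting split algebra to $\mathcal E$ by a version of Hilbert's Theorem 90.

### 7.1. Hilbert's Theorem 90

For $j\ge-1$, put
$$\Delta^j=(\kappa\otimes\Theta^{\otimes j+1})^{h\mathbb T},\qquad\Lambda^j=\pi_*\Delta^j,\qquad V^j=\Lambda^j[x^{-1}]=\pi_*D_k(\Theta^{\otimes j+1}).$$
The ring $V^{-1}=\mathbb F_q((x))[t^{\pm1}]$ is a graded field, and $V^0\ne0$. Each $\Delta^j$ is $x$-complete, being a limit of $\mathcal O$-modules on which $x$ is nilpotent. So each $\Lambda^j$ is derived $x$-complete.

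Call an element of $V^j$ *integral* if it comes from $\Lambda^j$. Write $a\otimes1$ and $1\otimes a$ for the two images of $a\in V^0$ in $V^1$.

As in Proposition 5.2, any homogeneous $\pi_*\mathcal O$-linear map $\ell\colon\Lambda^0\to\pi_*\mathcal O$ is realized by an equivariant left $\kappa$-linear map from $\kappa\otimes\Theta$ to a shift of $\kappa$. Applying that map to the last tensor factor gives maps $\ell\colon\Lambda^j\to\Lambda^{j-1}$ and $\ell\colon V^j\to V^{j-1}$. These are left linear over their targets, up to the Koszul sign. They commute with the cofaces that insert a unit before the last factor.

For $\ell=\rho$ these maps form a contracting homotopy. Hence
$$0\to V^{-1}\to V^0\to V^1\to\cdots\quad\text{is exact.}\tag{7.1}$$

**Lemma 7.1.** *Let $w\in V^1$ and $N\ge0$. Then $w$ is a finite sum of elements $(a\otimes1)(1\otimes b)$, with $a,b\in V^0$, plus $x^N$ times an integral element.*

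*Proof.* Let $\Pi=\pi_*(\Delta^0\otimes_{\mathcal O}\Delta^0)$. We have $\Pi[x^{-1}]=V^0\otimes_{V^{-1}}V^0$. It therefore suffices to show that the cokernel of the multiplication map $\Pi\to\Lambda^1$ is $x$-divisible.

By Lemma 5.1, the map $\Delta^0\otimes_{\mathcal O}\Delta^0\to\Delta^1$ becomes an equivalence after applying $\kappa\otimes_{\mathcal O}-$. By (5.1), $x$ acts invertibly on its cofibre $C$. The cokernel in question is the kernel of the boundary map $\pi_*C\to\Pi_{*-1}$. This kernel is divisible if the image of the boundary map is torsion-free. The image is divisible, so it suffices to show that $\Pi$ has no nonzero divisible torsion submodule.

Call an $O$-module *reduced* if it has no nonzero divisible submodule. Derived complete modules are reduced. By the Künneth sequence, it suffices to prove the following: if $A$ and $B$ are reduced, then so are $\mathrm{Tor}_1(A,B)$ and the torsion submodule of $A\otimes B$.

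A free resolution of $B$ embeds $\mathrm{Tor}_1(A,B)$ in a direct sum of copies of $A$, so it is reduced. The torsion submodule of $A\otimes B$ is an extension of $(A/A_{\rm tors})\otimes B_{\rm tors}$ by $A_{\rm tors}\otimes B$. It remains to show that $T\otimes H$ is reduced whenever $T$ is reduced and torsion, and $H$ is arbitrary.

Choose a basic submodule $H_0\subseteq H$ [KT]. This is a pure submodule which is a direct sum of cyclic modules and has divisible quotient. Since $T\otimes(H/H_0)=0$, purity gives $T\otimes H\cong T\otimes H_0$. This is a direct sum of modules $T$ and $T/x^i$, so it is reduced. ∎

The next proof is the classical Poincaré series argument, with $\rho$ in place of the trace.

**Lemma 7.2.** *Let $\gamma\in GL_d(V^1)$ have central entries of degree zero, and suppose that $\gamma_{01}\gamma_{12}=\gamma_{02}$ in $GL_d(V^2)$. Put*
$$M=\{z\in(V^0)^d:\ \gamma\,(1\otimes z)=z\otimes1\}.$$
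*Then $M$ is finite-dimensional over $V^{-1}$, and $V^0\otimes_{V^{-1}}M\to(V^0)^d$ is an isomorphism.*

*Proof.* For $z\in(V^0)^d$, put $T(z)=\rho(\gamma(1\otimes z))$. Write $z_2=1\otimes1\otimes z$. Then
$$\gamma\,(1\otimes Tz)=\rho(\gamma_{01}\gamma_{12}z_2)=\rho(\gamma_{02}z_2)=Tz\otimes1,$$
so $T$ takes values in $M$. For $z\in M$ we have $Tz=\rho(z\otimes1)=z$.

*Surjectivity.* Consider the map $(V^1)^d\to(V^0)^d$ given by $w\mapsto\rho(\gamma w)$. It sends $(a\otimes1)(1\otimes z)$ to $aT(z)\in V^0M$, and it sends the columns of $\gamma^{-1}$ to the standard basis vectors.

Approximate these columns using Lemma 7.1, with $N$ so large that $x^{N-1}\gamma$ is integral. We find that $V^0M$ contains the images of $d$ vectors in $(\Lambda^0_0)^d$ that are congruent to the standard basis modulo $x$. These vectors form a basis, because $x$ lies in the Jacobson radical of $\Lambda_0^0$.

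*Finiteness.* By Lemma 7.1, write $\gamma=\gamma'+x\gamma''$, where $\gamma''$ is integral and the entries of $\gamma'$ are finite sums of elements $(a\otimes1)(1\otimes b)$. Correspondingly $T=T'+xT''$.

The operator $T''$ comes from an endomorphism of the derived complete module $(\Lambda^0)^d$. So $1-xT''$ is bijective, by derived Nakayama. The vector $T'(z)$ depends linearly on finitely many scalars $\rho(bz_i)\in V^{-1}$, where the $z_i$ are the coordinates of $z$.

For $z\in M$ we have $(1-xT'')z=T'z$. Hence finitely many functionals $z\mapsto\rho(bz_i)$ separate the elements of $M$. So $M$ is finite-dimensional. After clearing denominators, its dual is spanned by functionals $z\mapsto\ell(z_i)$ with $\ell\colon\Lambda^0\to\pi_*\mathcal O$.

*Injectivity.* Let $(z^{(\nu)})$ be a homogeneous basis of $M$, and let $\sum a_\nu z^{(\nu)}=0$ be a homogeneous relation. Apply $-\otimes1$ and multiply by $\gamma^{-1}$ to obtain
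$$\sum_\nu(a_\nu\otimes1)(1\otimes z^{(\nu)})=0.$$
Applying $\ell$ to the $i$-th coordinate gives $\sum_\nu a_\nu\,\ell(z_i^{(\nu)})=0$. The nonzero terms all have the same Koszul sign, since $V^{-1}$ is even. These functionals span the dual of $M$, so every $a_\nu$ vanishes. ∎

### 7.2. Construction of $\mathcal E_U$

Put $\mathfrak E=D_e(\mathbb S)\simeq P_e(\mathbb S)$, so that $\pi_*\mathfrak E=\mathcal E[u^{\pm1}]$. Fix an open normal subgroup $U$, and let $G=\mathbb G_n/U$, $d=|G|$ and $b=\tau_{\geq0}E_n^{hU}$. Define cosimplicial commutative rings
$$A^\bullet=D_e(\Theta^{\otimes\bullet+1}),\qquad Z^\bullet=(A^\bullet)^{\varphi=1},\qquad Z_U^\bullet=\Phi_e(\mathrm{THH}(b)\otimes\Theta^{\otimes\bullet+1}).$$
These are $K(n+1)$-local $E$-algebras. Since $k$ is a finite $e$-module, $\pi_*(A^j/\mathfrak m)=V^j$. Propositions 3.2, 3.3 and 5.2 give
$$\mathrm{Tot}\,Z_U^\bullet\simeq\hat L(E\otimes\mathbf K(E_n^{hU})),\tag{7.2}$$
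because this equivalence can be checked modulo $\mathfrak m$.

By (6.1), each of the $j+1$ copies of $s$ determines a $G$-equivariant $T(n)$-equivalence
$$b\otimes s^{\otimes j+1}\to\prod_Gs^{\otimes j+1}.$$
By (P) and Proposition 3.2, each of these gives an equivalence $Z_U^j\simeq\prod_GZ^j$ of $Z^j$-algebras. Consequently $Z_U^0\otimes_{Z^0}Z^j\simeq Z_U^j$ along every map $[0]\to[j]$.

Define
$$N^\bullet=Z_U^\bullet\otimes_{Z^\bullet}A^\bullet,\qquad\mathfrak E_U=\mathrm{Tot}\,N^\bullet.$$
Then $\mathfrak E_U$ is a $K(n+1)$-local commutative $\mathfrak E$-algebra. It has a $G$-action and a semilinear endomorphism $\varphi$ induced by $1\otimes\varphi$. Since $Z_U^j$ is finite free over $Z^j$, we have $(N^\bullet)^{\varphi=1}=Z_U^\bullet$. So (7.2) becomes
$$\mathfrak E_U^{\varphi=1}\simeq\hat L(E\otimes\mathbf K(E_n^{hU})).\tag{7.3}$$

*The algebra $\mathfrak E_U$ splits over $A^0$.* The cosimplicial $V^\bullet$-module $\pi_*(N^\bullet/\mathfrak m)$ is free of rank $d$ in each degree, and is obtained from degree zero by base change along each vertex. It is therefore given by a cocycle $\gamma\in GL_d(V^1)$. The entries of $\gamma$ come from $\pi_0A^1$, so they are central.

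By Lemma 7.2, this cosimplicial module is $V^\bullet\otimes_{V^{-1}}M$. By (7.1), the spectral sequence of the totalization collapses, and $\pi_*(\mathfrak E_U/\mathfrak m)=M$.

Since $\mathfrak E_U$ is $\mathfrak m$-complete and $M$ is finite-dimensional, $\pi_*\mathfrak E_U$ is finitely generated over $\pi_*\mathfrak E$. As $\mathcal E$ is regular local, $\mathfrak E_U$ is a finite cell $\mathfrak E$-module. Moreover, the map
$$A^0\otimes_{\mathfrak E}\mathfrak E_U\longrightarrow N^0\simeq\prod_GA^0\tag{7.4}$$
is an equivalence modulo $\mathfrak m$, and hence an equivalence.

*The algebra $\mathfrak E_U$ is étale and Galois.* Because $V^0\neq0$, base change to $A^0$ is conservative on finite $\mathfrak E$-modules. So (7.4) shows that the Galois map
$$\mathfrak E_U\otimes_{\mathfrak E}\mathfrak E_U\longrightarrow\prod_G\mathfrak E_U\tag{7.5}$$
is an equivalence.

Let $d_0$ and $d_1$ be the dimensions of the even and odd parts of $M$. By (7.5), $(d_0+d_1)^2=d(d_0+d_1)$. Since $M\neq0$, we get $d_0+d_1=d$.

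The trace of the identity of the finite module $\mathfrak E_U$ is the integer $d_0-d_1$. By (7.4), its image in $\pi_0A^0$ is $d$. A nonzero $K(n+1)$-local commutative ring has nonzero rationalization [MNN1], so $\mathbb Z\to\pi_0A^0$ is injective. Thus $d_0-d_1=d$, and so $d_1=0$.

It follows that $\mathfrak E_U$ is a free $\mathfrak E$-module on $d$ even generators. By (7.5), $\mathcal E_U=\pi_0\mathfrak E_U$ is a finite étale $G$-Galois $\mathcal E$-algebra. The long exact sequence of (7.3) is now the sequence in Theorem D.

The construction is functorial in $\mathbb G_n/U$ and natural for automorphisms of $E$. This gives the compatibility and the equivariance. Finally, take the $K(n+1)$-local colimit of (7.3) over $U$. By (6.1) and (P), the right side becomes $\hat L(E\otimes\mathbf K(E_n))$. Each $\mathcal E_U$ is flat over $\pi_0E$, so
$$\pi_*\hat L\,\mathrm{colim}_U\,\mathfrak E_U=(\mathrm{colim}_U\,\mathcal E_U)^\wedge_{\mathfrak m}[u^{\pm1}].$$
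This proves the last assertion. ∎
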